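\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\P{\mathbb P}
\def\h{\hbar}\def\la{\lambda}\def\om{\omega}\def\ka{\kappa}\def\dl{\delta}\def\eps{\varepsilon}
\def\G{\widehat\Gamma}\def\U{\mathcal U}\def\A{\mathcal A}\def\O{\mathcal O}\def\I{\mathcal I}
\def\e{\mathsf e}\def\Re{\operatorname{Re}}\def\Ch{\operatorname{Ch}}\def\ev{\operatorname{ev}}
\def\End{\operatorname{End}}\def\Ext{\operatorname{Ext}}\def\Res{\operatorname*{Res}}
\begin{document}

\title[Quantum differential equations of zero loci]{Quantum differential equations of zero loci: non-ambient solutions, integral representations, and Stokes data}
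\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be the zero locus of a transverse section of a globally generated bundle $E$ on a smooth projective variety $X$. We first extend the Quantum Lefschetz Theorem from ambient classes to the whole cohomology of $Y$, whenever $E$ separates points or is homogeneous on a flag variety. We then give integral representations of solutions of the quantum differential equation of $Y$, for split and non-split $E$, when $c_1(X)-c_1(E)$ is ample. Finally, with no Fano or semisimplicity assumption, we prove that the compatibility of Stokes data with the Gamma lattice passes from $X$ to the ambient part of $Y$. In the two cases above it passes to the whole cohomology of $Y$, over $\Q$ in the homogeneous case and over $\Z$ when $E$ separates points.
\end{abstract}
\maketitle

\section{Introduction}

\noindent 1.1\ \ {\bf Background.} The quantum cohomology of a smooth projective variety $X$ parametrizes an isomonodromic family of systems
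\begin{equation}\label{de}
\partial_z\zeta=\Big(\U+\frac{\mu}{z}\Big)\zeta ,
\end{equation}
where $\U$ is quantum multiplication by the Euler field and $\mu$ is the grading operator. In the semisimple case, Dubrovin's conjecture \cite{Du} and its refinements \cite{GGI,CDG} predict that the Stokes bases of \eqref{de} come from exceptional collections, by way of the Gamma class. In general, the Stokes decomposition of the space of solutions is expected to be defined over $\Q$ \cite{KKP}, and even over the lattice $K(X)$. The latter is the topological form \cite[\S2]{IrG} of the conjecture of Sanda and Shamoto \cite{SS}. We denote these two properties by $(\Gamma_\Q)$ and $(\Gamma_\Z)$, see Definition \ref{defG}.

The conjectures have been established family by family. Examples are Grassmannians \cite{GGI,CDG}, toric Fano manifolds \cite{FZ}, quadrics \cite{HK}, Fano complete intersections of index $>1$ in $\P^n$ at the origin \cite{SS}, and del Pezzo surfaces \cite{HKLS}. See also \cite{HKLS2} for Milnor hypersurfaces.

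\medskip
\noindent 1.2\ \ {\bf The Main Problem.} Throughout, $\iota\colon Y\to X$ is the non-empty zero locus of a transverse section of a bundle $E$ of rank $r$, and $\ka:=c_1(X)-c_1(E)$. Cotti \cite{Co} posed the problem of representing the solutions of \eqref{de} by integrals when $Y$ is a Fano complete intersection. His main theorems \cite[\S7]{Co} concern the \emph{master functions} of $Y$, which are the components of the solutions along the unit. They state that these functions are among the Laplace multitransforms of master functions of the ambient space, in two cases:
\begin{itemize}
\item $E$ is a sum of fractional powers of $\det TX$;
\item $X$ is a product, and $E$ is an external product of such powers.
\end{itemize}
As an application he computed the monodromy data of Hirzebruch surfaces. Related Laplace transforms appear in \cite{IrP,GI,IMM}, and the method is developed further in \cite{Co2}.

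Three questions remain: how to treat a general $E$, how to reach the solutions which master functions do not detect, and how to pass the monodromy data from $X$ to $Y$ in general.

\medskip
\noindent 1.3\ \ {\bf Non-ambient cohomology.} The usual Quantum Lefschetz Theorem concerns only the subspace $\iota^*H^\bullet(X)$. We introduce a topological condition on a globally generated $E$, which we call \emph{visibility}. It holds if $E$ separates points, and also if $E$ is homogeneous on $X=G/P$ (Proposition \ref{vis}). Theorem \ref{transfer} asserts that, for visible $E$, a single homomorphism of $\Q$-algebras $\varrho$ maps the fundamental solution of the $E$-twisted theory of $X$ to the fundamental solution of $Y$ on \emph{all} of $H^\bullet(Y)$, odd part included.

The proof uses the convolution algebras of Springer theory \cite{CGi}. These entered quantum cohomology, for symplectic resolutions, in \cite{BMO}. Non-ambient insertions for complete intersections in $\P^n$ were treated by other methods in \cite{Hu,ABPZ}.

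\medskip
\noindent 1.4\ \ {\bf Main results.} Assume first that $\ka$ is ample. Theorem \ref{first} gives a Laplace integral for any sum of nef line bundles. Theorem \ref{second} gives a one-dimensional integral of solutions for $\P(E^\vee)$, for any globally generated $E$ of rank $\geq2$. Corollary \ref{all} identifies exactly which of these integrals are master functions of $Y$. For visible $E$, it represents a full fundamental system of \eqref{de}.

Our principal result, Theorem \ref{main}, needs no assumption on $\ka$. \emph{Let $X$ satisfy $(\Gamma_\Z)$ and let $E$ be globally generated. At all points of the big quantum cohomology of $Y$ restricted from a neighbourhood of the large radius limit of $X$:}
\begin{enumerate}
\item \emph{the Stokes decomposition of the ambient part is defined over $\iota^*K(X)$;}
\item \emph{if $E$ is visible, that of the whole of $H^\bullet(Y)$ is defined over $\Q$;}
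\item \emph{if $E$ is visible and ample, it is defined over $K(Y)$.}
\end{enumerate}
Unconditional cases are listed in Corollary \ref{uncond}. Corollary \ref{dub} is the resulting Lefschetz theorem for the refined Dubrovin conjecture in $K$-theory.

We do not lift these decompositions to $D^b(Y)$, we do not treat non-ambient \emph{parameters}, and we do not know whether (2) holds over $\Z$ or without visibility. Removing all positivity assumptions from (1) would prove $(\Gamma_\Z)$ for every variety (Remark \ref{sharp}).

\medskip
\noindent 1.5\ \ {\bf Plan of the paper.} Section \ref{s2} sets up the monodromy data. Section \ref{s3} constructs $\varrho$, and Section \ref{s4} contains the integral representations. Section \ref{s5} proves an auxiliary statement on projective bundles. In Section \ref{s6} we obtain the Stokes data of $Y$ as a limit of those of $\P(E^\vee\oplus\O)$.

\section{Monodromy data of quantum cohomology}\label{s2}

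\subsection{Notations and conventions}
We follow \cite[\S2]{IK} and \cite[\S1]{IrG}. Put $n=\dim X$, $H(X)=H^\bullet(X,\C)$, and let $K(X)$ be $K^0_{\rm top}(X)\oplus K^1_{\rm top}(X)$ modulo torsion. Parameters $\tau$ are always even, so the two parities never mix. Degrees are complex degrees, and ${}^T$ is the adjoint for the Poincar\'e pairing.

Fix a $\Z$-basis $\om_1,\dots,\om_b$ of the N\'eron--Severi group modulo torsion, consisting of nef classes with ample sum $\om$. Write $Q^\beta=\prod Q_i^{\om_i\cdot\beta}$ and $Q^{-\om}=\exp(-\sum\om_i\log Q_i)$. Set
\begin{equation}\label{M}
M_X(Q,\tau,\h)\phi=\phi+\sum_{(\beta,m)\ne0}\frac{Q^\beta}{m!}\,\ev_{2*}\Big(\frac{\ev_1^*\phi\prod_{i>2}\ev_i^*\tau}{\h-\psi_2}\cap[\overline{\mathcal M}_{0,m+2}(X,\beta)]^{\rm vir}\Big).
\end{equation}
The $J$-function is $M_X1$. The operator $M=M_X$ is homogeneous of degree $0$, and
\[
\h\partial_\phi M=M\circ(\phi\star),\qquad M(-\h)^TM(\h)=1,\qquad M(Q,\tau+\dl)=e^{\dl/\h}M(Qe^\dl,\tau)\quad(\dl\in H^2).
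\]
We say that quantum cohomology \emph{converges} if its structure constants converge on a polydisc around $(Q,\tau)=0$. Then $M$ converges there for all $\h\neq0$, and $Z=M^{-1}\h^{-\mu}\h^{c_1(X)}$ is a fundamental solution of
\begin{equation}\label{deh}
\h\partial_\h s=(\U/\h-\mu)s .
\end{equation}
This is \eqref{de} with $z=-1/\h$. We identify solutions with vectors of $H(X)$ through $Z$. The matrix $ZQ^{-\om}$ is also flat in $(Q,\tau)$.

Let $\G(E)=\prod\Gamma(1+\rho_i)$, where the $\rho_i$ are the Chern roots of $E$. Put $\Ch=(2\pi i)^{\deg}\operatorname{ch}$ and $A_X(\alpha)=(2\pi)^{-n/2}\G(TX)\Ch(\alpha)$. The \emph{Gamma lattice} is $Q^{-\om}A_X(K(X))$. On it the pairing $[s,s')=(s(e^{-\pi i}\h),s'(\h))$ equals the Euler form $\chi$, up to a constant factor on $K^1$. The form $\chi$ is unimodular, and the monodromy in $\h$ is an isometry of the lattice.

\subsection{Stokes projectors}
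Consider any system of the form \eqref{deh}. Call $(\theta,a)\in\R^2$ \emph{admissible} if $\Re(e^{-i\theta}u)\neq a$ for all eigenvalues $u$ of $\U$. For such a pair put
\[
F(\theta,a)=\{s:\ s=O(e^{-a/|\h|})\text{ as }\h\to0,\ \arg\h=\theta\}.
\]
Call $\theta$ \emph{separating} if distinct eigenvalues have distinct values of $\Re(e^{-i\theta}u)$.

\begin{lem}\label{growth}
\begin{enumerate}
\item The dimension of $F(\theta,a)$ is the number of eigenvalues with $\Re(e^{-i\theta}u)>a$, counted with multiplicity. The space depends continuously on $\U$.
\item It is locally constant in $(\theta,a)$, and along isomonodromic families $\h\,ds=-Cs$ with $C$ a holomorphic matrix-valued one-form independent of $\h$.
\item The space of solutions is $F(\theta,a)\oplus F(\theta+\pi,-a)$.
\item If $\theta$ is separating, the space of solutions is a direct sum $\bigoplus_uB_u$ such that $F(\theta',a)=\bigoplus_{\Re(e^{-i\theta'}u)>a}B_u$ for all $\theta'\in[\theta,\theta+\pi]$.
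\end{enumerate}
\end{lem}
\begin{proof}
In the variable $w=1/|\h|$ the system reads $ds/dw=(-e^{-i\theta}\U+\mu/w)s$. So (1) is the roughness of exponential dichotomies \cite{Cop}.

By (1), $F(\theta,a)=F(\theta,a+\eps)$ for small $\eps$. Moving $\theta$ or the parameters by $\eta$ changes $|s|$ by a factor at most $e^{O(\eta)/|\h|}$. This gives an inclusion between the nearby spaces, and (2) follows by counting dimensions.

For (3), let $s$ lie in both spaces and put $v=e^{i\theta}(a+it)$, $t>0$. By (2), $s=O(|e^{-v/\h}|)$ on the rays $\theta+\eta$ and $\theta+\pi-\eta$ for small $\eta>0$. By Phragm\'en--Lindel\"of the same bound holds between them. So $s\in F(\theta+\pi/2,t)$ for all large $t$, and $s=0$. The dimensions are complementary.

For (4), put $a_u=\Re(e^{-i\theta}u)$ and $B_u=F(\theta,a_u-\eps)\cap F(\theta+\pi,-a_u-\eps)$ with $\eps$ small. By (3) these spaces split both filtrations. The previous argument, with $v=u-i\eps'e^{i\theta}$ and $\eps'>0$ arbitrarily small, gives $B_u\subseteq F(\theta',a)$ whenever $\Re(e^{-i\theta'}u)>a$. Again the dimensions agree.
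\end{proof}

Let $\Pi(\theta,a)$ be the projector onto the first summand in (3). A morphism of systems commutes with these \emph{Stokes projectors}, even if it shifts $\mu$ by a constant. For systems of exponential type, the $B_u$ are the usual Hukuhara--Turrittin blocks.

\begin{defn}\label{defG}
Let $\Bbbk=\Z$ or $\Q$. The variety $X$ satisfies $(\Gamma_\Bbbk)$ if its quantum cohomology converges and all Stokes projectors preserve $Q^{-\om}A_X(K(X)\otimes\Bbbk)$, at all points of the polydisc with $\prod Q_i\neq0$.
\end{defn}

Call $F=F(\theta,a)$ \emph{unimodular} if it is spanned by a submodule of $K(X)\otimes\Bbbk$ on which $\det\chi$ is a unit. Letting $\h\to0$ shows that $[F,F(\theta+\pi,-a))=0$. So the second summand in (3) is the right orthogonal of $F$. Hence $\Pi(\theta,a)$ preserves $K(X)\otimes\Bbbk$ if and only if one of the two summands is unimodular, and then both are. Call a point \emph{generic} if $\U$ has the maximal number of distinct eigenvalues there.

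\begin{lem}\label{prop}
Let quantum cohomology converge. If all $F(\theta,a)$ are unimodular at one generic point and for one separating $\theta$, then $(\Gamma_\Bbbk)$ holds.
\end{lem}
\begin{proof}
The $B_u$ are then semiorthogonal and unimodular, so any sum of them is unimodular. By Lemma \ref{growth}(4) the hypothesis passes to all $\theta'\in[\theta,\theta+\pi]$. By iteration and monodromy it passes to all $\theta'$.

Near a generic point, the flag $F(\theta,\cdot)$ of a separating $\theta$ is constant by Lemma \ref{growth}(2). So the property is open and closed in the generic locus, which is connected and dense. At any other point, $F(\theta,a)$ equals its value at nearby generic points.
\end{proof}

In particular $(\Gamma_\Bbbk)$ depends neither on the polydisc nor on the basis $(\om_i)$.

\section{Quantum Lefschetz Theorem for the whole cohomology}\label{s3}

\subsection{Twisted theories}
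Let $E$ be globally generated, or a sum of nef line bundles. The spaces $H^0(C,f^*E)$ form a bundle $E_\beta$ on the moduli stack in \eqref{M}. Let $E'_\beta$ be the kernel of the surjection $E_\beta\to\ev_2^*E$. Inserting the Euler class of $E'_\beta$ in \eqref{M} defines $M_E$. Inserting its $\C^*$-equivariant Euler class defines $M_E^\la$.

The matrix $Z_E=M_E^{-1}\h^{-\mu}\h^\ka$, with $\mu=\deg-\frac{n-r}2$, solves a system \eqref{deh}. By \cite{KiKP}, the localized Euler class of the induced section of $E_\beta$ cuts out the virtual class for $Y$. Therefore
\begin{equation}\label{QL}
\iota^*M_E(Q,\tau)=M_Y(Q,\iota^*\tau)\,\iota^*,
\end{equation}
where curve classes of $Y$ are pushed forward to $X$.

Now let $E$ be globally generated. Put $V=E^\vee$, $\e=\prod(\la-\rho_i)$ and $Q'^\beta=(-1)^{c_1(E)\cdot\beta}Q^\beta$. Let $M_V^\la$ be the operator \eqref{M} of the equivariant theory of the total space of $V$. Its coefficients are polynomial in $\la$. We use three known results.

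\smallskip
\noindent\emph{Quantum Serre duality} \cite[\S10]{CoG}, \cite[\S2]{IMM}. We have
\begin{equation}\label{QS}
M_E^{-\la}(Q,\tau)=\e^{-1}M_V^\la(Q',\tau^*)\,\e=\big(M_V^\la(Q',\tau^*,-\h)^T\big)^{-1}.
\end{equation}
Here $\tau=\tau^*+O(Q)$ is the coefficient of $\h^{-1}$ in the right-hand side applied to $1$.

\smallskip
\noindent\emph{Shift operator} \cite[\S\S1.3, 2]{IK}. There is an operator $\mathbb S$ with no negative powers of $\h$ such that
\begin{equation}\label{shift}
\e\,M_V^{\la-\h}=M_V^\la\,\mathbb S .
\end{equation}

\noindent\emph{Mirror theorem} \cite[Theorem 1.1]{IK}. Let $W$ have rank $\geq2$ and Chern roots $w_i$, with $W^\vee$ globally generated. Let $\pi\colon\P(W)\to X$ be the bundle of lines, $p=c_1(\O(1))$, and $q$ the Novikov variable dual to $p$. Put
\begin{equation}\label{mirror}
\mathbf I(\tau,t)=\sum_{m\ge0}\frac{q^me^{t(m+p/\h)}}{\prod_{c=1}^m\prod_i(p+w_i+c\h)}\,M_W^{p+m\h}(\tau).
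\end{equation}
Then $\h\mathbf I1$, with $\h\mapsto-\h$, lies on the Givental cone of $\P(W)$.

\smallskip
Note that $\mathbf I\phi=\h\partial_\phi\mathbf I1$. We also use a standard property of the cone. Suppose a family on it has the form $1+\hat\tau/\h+O(\h^{-2})$ at some parameter, in the normalization of $M1$. Then it equals $M(\hat\tau)1$ there, and $\h$ times any of its first derivatives equals $M(\hat\tau)v$, where $v$ has no negative powers of $\h$.

\subsection{The transfer homomorphism}
Let $E$ be globally generated, $S=H^0(X,E)$, and
\[
\mathcal Y=\{(x,s)\in X\times S: s(x)=0\},\qquad f\colon\mathcal Y\to S,\qquad\mathcal F=Rf_*\Q_{\mathcal Y}.
\]
The space $\mathcal Y$ is a vector bundle over $X$ and $f$ is proper. We have $f^{-1}(0)=X$, and $Y=f^{-1}(s_0)$ for a regular value $s_0$. The graded algebra
\[
\mathcal E=\Ext^\bullet(\mathcal F,\mathcal F)\cong H^{BM}_\bullet(\mathcal Y\times_S\mathcal Y,\Q)
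\]
acts by convolution \cite[\S\S2.7, 8.6]{CGi} on $H^\bullet(\mathcal Y)=\mathcal F_0=H^\bullet(X)$ and on $\mathcal F_{s_0}=H^\bullet(Y)$. The restriction $\iota^*$ is $\mathcal E$-linear. Let $\A\subseteq\End H^\bullet(X,\Q)$ be the image of $\mathcal E$.

By the decomposition theorem \cite{BBD}, $\mathcal F\otimes\C\cong\bigoplus_aV_a\otimes P_a$. Here the $P_a$ are pairwise non-isomorphic simple perverse sheaves, and the $V_a\neq0$ are graded vector spaces.

\begin{defn}
The bundle $E$ is \emph{visible} if every $P_a$ has non-zero stalk at $0\in S$.
\end{defn}

\begin{thm}\label{transfer}
Let $E$ be visible. The action of $\mathcal E$ on $H^\bullet(Y,\Q)$ factors through a graded homomorphism $\varrho\colon\A\to\End H^\bullet(Y,\Q)$, with the following properties.
\begin{enumerate}
\item For $\gamma\in H(X)$ we have $\gamma\cup\in\A_\C$ and $\varrho(\gamma\cup)=\iota^*\gamma\cup$.
\item The coefficients of $M_E$ lie in $\A_\C$, and $M_Y(Q,\iota^*\tau)=\varrho(M_E(Q,\tau))$ on all of $H(Y)$.
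\item If $x\in\A_\C$ kills $\ker\iota^*$, then the image of $\varrho(x)$ lies in $\iota^*H(X)$.
\end{enumerate}
\end{thm}
\begin{proof}
An element $x\in\mathcal E_\C$ has components in $\operatorname{Hom}(V_a,V_{a'})\otimes\Ext^k(P_a,P_{a'})$, $k\geq0$. Its part with $k=0$ is $\sum_ax_a\otimes{\rm id}$, with $x_a\in\End V_a$.

On $H(X)=\bigoplus V_a\otimes H^\bullet(P_a)_0$, the parts with $k>0$ strictly raise the degree in the second factor. Since $H^\bullet(P_a)_0\neq0$, we obtain:
\begin{equation}\label{kill}
\text{if $x$ kills $V_a\otimes H^\bullet(P_a)_0$, then $x_a=0$.}
\end{equation}
Near $s_0$ the map $f$ is a locally trivial fibration. So there each $P_a$ is zero or a local system placed in degree $-\dim S$. The parts with $k>0$ therefore act on $H(Y)$ by zero, and $x$ acts as $\sum x_a\otimes{\rm id}$. By \eqref{kill}, an element that kills $H(X)$ kills $H(Y)$. This defines $\varrho$ over $\Q$. Property (1) holds because $\gamma$ is a morphism from $\C_{\mathcal Y}$ to a shift of itself.

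(2) Fix $\beta,m,k$. Let $\mathcal M$ be the moduli stack and $\xi=\psi_2^k\prod_{i>2}\ev_i^*\tau\cap[\mathcal M]^{\rm vir}$. On $\mathcal M\times S$ the bundle $E_\beta$ has the tautological section $\sigma(g,s)=g^*s$. Its zero locus maps properly to $\mathcal Y\times_S\mathcal Y$ by $(\ev_1,\ev_2,{\rm id})$. Cap $\xi\times[S]$ with the localized Euler class of $\sigma$ and push forward. This gives an element $x\in\mathcal E_\C$.

The image of $\sigma$ in $\ev_2^*E$ cuts out the vector bundle $\ev_2^*\mathcal Y$ over $\mathcal M$, and on this bundle $\sigma$ is a section of $E'_\beta$. By multiplicativity of Euler classes, $x$ acts on $H(\mathcal Y)=H(X)$ as $\phi\mapsto\ev_{2*}(\ev_1^*\phi\cup e(E'_\beta)\cap\xi)$. This is the corresponding coefficient of $M_E$.

On $H(Y)$, the element $x$ acts through its Gysin restriction to the fibre $Y\times Y$ over $s_0$. Localized Euler classes commute with this restriction. By \cite{KiKP}, the result is the corresponding coefficient of $M_Y$.

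(3) Suppose that $P_a$ is not constant. Over the regular values it is zero or a non-trivial simple local system, so it has no invariant vectors. Hence $V_a\otimes H^\bullet(S,P_a)\subseteq\ker\iota^*$, and $x_a=0$ by \eqref{kill}. The image of $\varrho(x)$ thus lies in the stalk of the constant summand, which consists of restrictions of global classes.
\end{proof}

\begin{prop}\label{vis}
The bundle $E$ is visible in each of the following cases.
\begin{enumerate}
\item $E$ separates points, i.e.\ $S\to E_x\oplus E_y$ is onto for all $x\neq y$. Such an $E$ is also ample.
\item $X=G/P$, and $E$ is homogeneous and globally generated.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The natural map $g\colon V\to S^\vee$ is proper, contracts the zero section, and is injective elsewhere. In particular $\P(V)\to\P(S^\vee)$ is finite, so $E$ is ample. Up to shift, the simple summands of $Rg_*\C_V$ are the intersection complex of $g(V)$ and possibly the skyscraper at $0$. Both have non-zero compactly supported cohomology.

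The subbundles $\mathcal Y\subseteq X\times S$ and $V\subseteq X\times S^\vee$ are annihilators of each other. So the Fourier--Sato transform takes $\mathcal F\otimes\C$ to a shift of $Rg_*\C_V$. This transform is an equivalence on conic complexes, and it exchanges the stalk at $0$ with compactly supported cohomology \cite[\S3.7]{KS}. The claim follows.

(2) The Bruhat decomposition paves $X\times X$ by affine spaces, each inside one $G$-orbit. Over each of them $\mathcal Y\times_S\mathcal Y$ is a vector bundle. So $\mathcal E$ lives in even cohomological degrees, and so does its non-zero summand $\Ext^\bullet(P_a,P_a)$.

Suppose $(P_a)_0=0$. Put $\mathcal G=R\mathcal Hom(P_a,P_a)$ and let $j$ be the inclusion of $0$. Then $j^!\mathcal G=R\mathrm{Hom}(j^*P_a,j^!P_a)=0$, so $\Ext^\bullet(P_a,P_a)=H^\bullet(S\setminus0,\mathcal G)$. The right-hand side has Euler characteristic $0$, because $\mathcal G$ is constructible for a $\C^*$-invariant stratification. This is a contradiction.
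\end{proof}

\section{Integral representations of solutions}\label{s4}

In this section $\ka$ is ample and $\dl\in H^2(X,\C)$. Then $\deg Q^\beta=\ka\cdot\beta>0$ for $\beta\neq0$ in the twisted theories. In the statements we put $Q=\h=1$.

\begin{lem}\label{order}
Let $B=\sum t^a\la^mB_{a,m}$ be a finite sum, with $a\geq1$ and $m\in\mathbb N^l$, where $B_{a,m}\in\End H(X)$ has degree $1-a-|m|$. The solution $N=1+O(t)$ of $t\partial_tN=N(\ka+B)-\ka N$ is entire in $(t,\la)$. Moreover $|N|\leq e^{o(|\la|)}$, locally uniformly in $t$.
\end{lem}
\begin{proof}
The Taylor coefficients satisfy $(j+\operatorname{ad}\ka)N_j=\sum N_{j-a}\la^mB_{a,m}$, and $|(j+\operatorname{ad}\ka)^{-1}|\le C/j$. Hence $|N|\leq\exp(C'\sum|t^a\la^m|)$, the sum being over the terms of $B$.

Put $L=1+|\la|$. Non-zero terms have $a+|m|\leq n+1$, so $N$ is bounded for $|t|\leq L^{-n}$. Put $R=L^{n/(n+1)}$, so that $|\la^m|\leq R^{a+|m|}$. After conjugation by $R^\mu$, the coefficients of the equation are $O(R)$ for bounded $t$. Gronwall's inequality, starting from $|t|=L^{-n}$, gives $|N|\leq\exp O(R\log 2L)$.
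\end{proof}

\subsection{Integral representations of the first kind}
The termwise Laplace transform below is the one used in \cite{Co}.

\begin{thm}\label{first}
Let $E$ be a sum of nef line bundles, with first Chern classes $\rho_1,\dots,\rho_r$. The integral
\[
\I(\dl)=\int_{\R_+^r}M_X\Big(\dl+\sum_j\rho_j\log x_j\Big)e^{-\sum x_j}\,dx
\]
converges absolutely, and
\begin{equation}\label{form}
\I(\dl)=e^{c(\dl)}\,\G(E)\,M_E(\dl)\,\Upsilon(\dl).
\end{equation}
Here $c$ is a linear combination of the $e^{\dl\cdot\beta}$ with $\ka\cdot\beta=1$. The matrix $\Upsilon$ is unipotent and polynomial in the $e^{\dl\cdot\beta}$, and $\Upsilon1=1$.
\end{thm}
\begin{proof}
Write $M_X(\dl)=\sum Q^\beta M_\beta$ and substitute $Q^\beta=t^{\ka\cdot\beta}\prod x_j^{\rho_j\cdot\beta}$. Lemma \ref{order} applies with $\la=x$ and $\ka+B=\ka\star$. The remaining factor $\prod x_j^{\rho_j}$ is polynomial in the $\log x_j$. So the integral converges and is entire in $t$, and its Taylor coefficients can be computed termwise. Thus $\I$ is $\G(E)$ times the value at $Q=\h=1$ of
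\[
I=\sum_\beta Q^\beta\prod_j\prod_{m=1}^{\rho_j\cdot\beta}(\rho_j+m\h)\,M_\beta .
\]
By \cite[Theorem 2]{CoG}, the family $I1$, with $\dl$ replaced by an arbitrary $\tau$, lies on the twisted cone. By homogeneity, $I1=1+(\dl+c)/\h+O(\h^{-2})$ at $\tau=\dl$, with $c$ as stated. Differentiating in $\tau$ gives $I=M_E(\dl+c)\Upsilon$, where $\Upsilon$ has no negative powers of $\h$ and $\Upsilon1=1$.

Finally, $\Upsilon=1+O(Q)$ is homogeneous of degree $0$ in variables of positive degree. So it is a polynomial, and $\Upsilon-1$ lowers the cohomological degree.
\end{proof}

\subsection{Integral representations of the second kind}

\begin{thm}\label{second}
Let $E$ be globally generated of rank $r\geq2$. Let $T$ be the relative tangent bundle of $\pi\colon\P(V)\to X$. There is a map $\Xi\colon H(X)\to H(\P(V))$, polynomial in $x$ and the $e^{\dl\cdot\beta}$, with $\Xi1=1$, such that
\[
\I(\dl)=(-1)^{r-1}\int_0^\infty\pi_*\Big(\G(T^\vee)e^{-\pi ic_1(T)}\,M_{\P(V)}\big(\dl+p\log x+\pi ic_1(T)\big)\,\Xi\Big)dx
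\]
converges absolutely and has the form \eqref{form}.
\end{thm}
\begin{proof}
Use \eqref{mirror} with $W=V$ and $\tau\in H^2(X)$. Since $\deg q=r\geq2$, homogeneity gives $\mathbf I1=1+(\tau+tp)/\h+O(\h^{-2})$. Hence $\mathbf I=M_{\P(V)}(\tau+tp)\,\Xi$ with $\Xi1=1$, and $\Xi$ is polynomial by homogeneity.

Take $\tau=\dl-\pi ic_1(E)$ and $t=\log x+\pi ir$, and note that $c_1(T)=rp-c_1(E)$. Write $N^\la$ for $M_V^\la(Q',\dl)$ at $Q=\h=1$. We use the identities
\[
\pi_*g(p)=\Res_{\la=0}\frac{g(\la)}{\e}\,d\la,\qquad\frac{(-1)^m\Gamma(1-y)}{\prod_{c=1}^m(y+c)}=-y\,\Gamma(-y-m),
\]
with $y=\la-\rho_i$ and nilpotent classes expanded first. They show that $(-1)^{r-1}$ times the integrand is
\[
\sum_{m\geq0}\Res_{s=-m}\prod_i\Gamma(s+\rho_i)\,N^{-s}x^{-s}ds=\frac1{2\pi i}\int_{\Re s=1}\prod_i\Gamma(s+\rho_i)\,N^{-s}x^{-s}ds .
\]
The contour can be closed because $|N^\la|\leq e^{o(|\la|)}$, by Lemma \ref{order}. For the same reason it can be moved to any line $\Re s=\sigma>0$, so the integrand is $O(x^{-\sigma})$ for every $\sigma>0$. Mellin inversion at $s=1$ gives $\I=\G(E)\,N^{\la}|_{\la=-1}$.

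By homogeneity, $\tau^*=\dl$ corresponds in \eqref{QS} to $\tau=\dl+c(\dl)$. So \eqref{QS} and \eqref{shift} give
\[
M_V^{\la-\h}(Q',\dl)=M_E^{-\la}(Q,\dl+c)\,\Upsilon,\qquad\Upsilon=\e^{-1}\mathbb S .
\]
The second formula shows that $\Upsilon$ has no negative powers of $\h$. The first shows that its coefficients are polynomial in $\la$, that it is homogeneous of degree $0$, and that $\Upsilon=1+O(Q)$. So $\Upsilon-1$ is a polynomial which lowers degrees, and $\Upsilon1=1$. Now set $\la=0$.
\end{proof}

\begin{cor}\label{all}
In either theorem, put $\dl_z=\dl+\ka\log z$.
\begin{enumerate}
\item The master functions of $Y$ at $\iota^*\dl$ are exactly the functions
\[
e^{-c(\dl)z}\int_Xa\cup\I(\dl_z)1,\qquad a\in\iota_*H(Y).
\]
\item If $E$ is visible, a fundamental system of solutions of \eqref{de} for $Y$ at $\iota^*\dl$ is
\[
e^{-c(\dl)z}\,z^\mu\,\varrho\big(\G(E)^{-1}\I(\dl_z)\Upsilon(\dl_z)^{-1}\big)^T .
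\]
\end{enumerate}
\end{cor}
\begin{proof}
We have $c(\dl_z)=c(\dl)z$. The master functions are the linear combinations of the components of $M_Y(\iota^*\dl_z)1$ \cite[\S5.1]{Co}. Since $\iota_*H(Y)$ is an ideal, (1) follows from \eqref{QL} and \eqref{form}. By homogeneity, $z^\mu M_Y(\iota^*\dl_z)^T=M_Y(\iota^*\dl,1/z)^Tz^\mu z^{c_1(Y)}$, which is a fundamental solution of \eqref{de}. So (2) follows from Theorem \ref{transfer}.
\end{proof}

The two cases of \cite{Co} are the special cases of (1) in which the argument of $M_X$ moves along $c_1(X)$, or along the first Chern classes of the factors.

\section{Stokes data of projective bundles}\label{s5}

The next statement is a tool for Section \ref{s6}. It is an analytic form of the formal decomposition of Iritani and Koto, who predicted it in \cite[\S1.2]{IK}. Convergence for split bundles is due to Koto \cite{Ko}, and the use of Gevrey estimates for such questions goes back to Iritani \cite{IrC}.

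\begin{prop}\label{pb}
If $X$ satisfies $(\Gamma_\Bbbk)$, so does $P=\P(W)$, for every vector bundle $W$ on $X$.
\end{prop}
\begin{proof}
We may assume that $W$ has rank $k\geq2$ and that $W^\vee$ is globally generated. We use the Novikov variables $(Q,q)$ of the basis $(\pi^*\om_i,p)$. Put $\theta_j=2\pi j/k$ and $\ell_j=e^{i\theta_j}q^{1/k}$ for $0\leq j<k$.

By \cite[Theorem 5.1]{IK}, there are a formal invertible change of variables $\hat\tau\mapsto(\sigma_j)_j$, from $H(P)$ to $H(X)^k$, and an isomorphism $\Phi=\bigoplus\Phi_j$ from the quantum connection of $P$ at $(Q,q,\hat\tau)$ to the sum of those of $X$ at $(Q,\sigma_j)$. (Our $\sigma_j$ is their $\varsigma_j-\frac1kc_1(W)\log q$.) The isomorphism is a homogeneous power series in $Q,\hat\tau,\h$, and it preserves the pairings. The values at $Q=\hat\tau=0$, marked by ${}^\circ$, satisfy
\begin{equation}\label{init}
\sigma_j^\circ=k\ell_j-c_1(W)\log\ell_j+O(q^{-1/k}),\qquad\Phi_j^\circ\pi^*=k^{-1/2}\ell_j^{-(k-1)/2}\big(1+O(q^{-1/k})\big).
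\end{equation}
Let $\Psi_j(\h)=\Phi_j(-\h)^T$ be the components of $\Phi^{-1}$.

By homogeneity, each coefficient of $\Phi$ and of $\varsigma_j$ is a monomial in $q$. So we can fix $q=q_0>0$. We take $q_0$ so large that the terms $O(q^{-1/k})$ of $\sigma_j^\circ$ lie in the domain of convergence for $X$. The other terms of $\sigma_j^\circ$ are absorbed by the string and divisor equations.

\medskip
\noindent{\bf Step 1: convergence.} At the origin, both operators $\U$ are $H(X)$-linear. Write $H(P)=\bigoplus_{m<k}p^mH(X)$ and conjugate by $\h^{\mu_X}$. The equation in $\h$ for $\Phi^\circ$ becomes a system of Poincar\'e rank one with diagonalizable leading term. Formal solutions of such a system are Gevrey of order one \cite{Ba}. So $\Phi^\circ$ and its inverse are Gevrey of order one.

Use $(Q,v)$ as coordinates, where $v_j=\sigma_j-\sigma_j^\circ$, and let $\vartheta$ be the radial vector field. Along $\vartheta$ the two connections are $\h\vartheta+C$ and $\h\vartheta+C'$, with $C=(\om+\vartheta\hat\tau)\star$. Both $C$ and $C'$ are independent of $\h$ and equal $\om\cup$ at the origin, and $C'$ converges. We have $\h\vartheta\Phi+C'\Phi-\Phi C=0$. In particular $\Phi^\circ$ commutes with $\om$.

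Put $\Phi=\Phi^\circ L$ and $B=(\Phi^\circ)^{-1}C'\Phi^\circ$. Denote by a subscript $\nu$ the part of degree $\nu$ in $(Q,v)$. Then $L_0=1$, and for $\nu\geq1$
\[
\h\nu L_\nu+[\om,L_\nu]-C_\nu=S_\nu:=\sum_{0<l<\nu}L_{\nu-l}C_l-\sum_{0<l\leq\nu}B_lL_{\nu-l}.
\]
Let $Dg=(g-g|_{\h=0})/\h$ and choose $N$ with $(\operatorname{ad}\om)^N=0$. The equation gives
\begin{equation}\label{rec}
L_\nu=\sum_{j<N}(-\operatorname{ad}\om)^j(D/\nu)^{j+1}S_\nu,\qquad C_\nu=\big([\om,L_\nu]-S_\nu\big)\big|_{\h=0}.
\end{equation}

Measure polynomials in $(Q,v)$ by the sum of the norms of their coefficients. Choose $K,R$ such that the coefficient of $\h^m$ in $B_l$ has norm at most $K^l(R/2)^mm!$ for $l\geq1$. For $g=\sum g^{(m)}\h^m$ and $a\in\mathbb N$ put
\[
\|g\|_a=\sup_m\frac{a!\,|g^{(m)}|}{R^m(m+a)!}.
\]
This norm is non-increasing in $a$, and
\[
\|B_lg\|_a\leq2K^l\|g\|_a,\qquad\|Dg\|_{a+1}\leq R(a+1)\|g\|_a .
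\]
So each factor $D/\nu$ in \eqref{rec} costs at most $RN$, as the index rises from $N(\nu-1)$ to at most $N\nu$. Put $y_0=1$ and $y_\nu=\|L_\nu\|_{N\nu}+|C_\nu|$. For a constant $c$ we obtain
\[
y_\nu\leq c\Big(\sum_{0<l<\nu}y_ly_{\nu-l}+\sum_{0<l\leq\nu}K^ly_{\nu-l}\Big).
\]
Hence $\sum_{\nu\ge1}y_\nu t^\nu$ is majorized by the analytic solution of $y=c\big(y^2+(1+y)\frac{Kt}{1-Kt}\big)$ with $y(0)=0$.

It follows that $C1=\om+\vartheta\hat\tau$ converges, so the change of variables is biholomorphic near the origin. Since $(m+a)!\leq2^{m+a}m!\,a!$, the Borel transforms $\widehat\Psi_j=\sum\Psi_j^{(m)}\zeta^m/m!$ are holomorphic for small $(Q,\hat\tau)$ on a fixed disc $|\zeta|<\eps$.

The quantum multiplications of $P$ are conjugate to those of $X$ by $\Phi|_{\h=0}$, so they converge at $q=q_0$. Each of their coefficients is a monomial in $q$ with non-negative exponent, so they converge for $|q|\leq q_0$.

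\medskip
\noindent{\bf Step 2: summation.} The equation in $\h$ for $\Psi_j$ becomes
\[
(\zeta-\mathsf A)\,\partial_\zeta\widehat\Psi_j=\widehat\Psi_j\mu_X-\mu_P\widehat\Psi_j,\qquad\mathsf A\Psi=\U_P\Psi-\Psi\,\U_X .
\]
At the origin the eigenvalues of $\mathsf A$ are the numbers $k(\ell_{j'}-\ell_j)$. For small parameters they therefore lie in $\{|\zeta|<\eps/2\}\cup\{\Re(\zeta/\ell_j)<0\}$. So $\widehat\Psi_j$ continues to the half-plane $\Re(\zeta/\ell_j)>0$, with polynomial growth.

The Laplace transform $\Psi_j^{\rm an}=\h^{-1}\int_0^\infty e^{-\zeta/\h}\widehat\Psi_jd\zeta$, taken along rays in this half-plane, is holomorphic in the parameters. It is asymptotic to $\Psi_j$ for $|\arg\h-\theta_j|<\pi$, and it intertwines the connections.

Hence $\Theta_j=Z_P^{-1}\Psi_j^{\rm an}Z_X$ is independent of $\h$ and holomorphic at the origin, and $Q^\om\Theta_jQ^{-\om}$ is constant. As $\Theta_j$ is single-valued, this constant commutes with each $e^{2\pi i\om_l}$, hence with $\om_l$. So $\Theta_j$ is constant and commutes with the $\om_l$.

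\medskip
\noindent{\bf Step 3: the constant.} We claim that, with a sign independent of $\alpha$,
\begin{equation}\label{orlov}
\Theta_jA_X(\alpha)=\pm\,q_0^{-p}A_P\big(\pi^*\alpha\otimes\O(-j)\big).
\end{equation}
We work at $Q=\hat\tau=0$. By \eqref{mirror}, for $l<k$,
\[
M_P(\phi p^l)=\phi\sum_m\frac{(p+m\h)^lq^m}{\prod_{c=1}^m\prod_i(p+w_i+c\h)}.
\]
Let $s=Z_P\,q^{-p}A_P(\pi^*\alpha\otimes\O(-j))$. We use $M_P^{-1}=M_P(-\h)^T$ and sum residues as in Theorem \ref{second}. This gives $\pi_*(p^ls)=(-\h q\partial_q)^l\pi_*s$ for $l<k$, and
\[
\h^{\mu_X}\pi_*s=(2\pi\h)^{-\frac{k-1}2}\,\h^{c_1(X)+c_1(W)}\,G\big((\ell_j/\h)^k\big)A_X(\alpha),
\]
where $G(x)=\frac1{2\pi i}\int_{\Re y=1}\prod_i\Gamma(y+w_i)x^{-y}dy$. Barnes' expansion of this Meijer function \cite[\S5.7]{Lu} is
\[
G(x)=(2\pi)^{\frac{k-1}2}k^{-1/2}x^{(c_1(W)-\frac{k-1}2)/k}e^{-kx^{1/k}}\big(1+O(x^{-1/k})\big),\qquad x\to+\infty,
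\]
and it may be differentiated.

So $s\in F(\theta_j,a)$ for $a$ slightly smaller than $k|\ell_j|$. This space has dimension $\dim H(X)$, so it is the image of $\Psi_j^{\rm an}Z_X$. Write $s=\Psi_j^{\rm an}Z_X\gamma$. By \eqref{init} and homogeneity, along $\arg\h=\theta_j$,
\[
\h^{\mu_X}\pi_*\Psi_j^{\rm an}Z_X\gamma=k^{-1/2}\ell_j^{-\frac{k-1}2}e^{-k\ell_j/\h}\big(1+O(\h)\big)\ell_j^{c_1(W)}\h^{c_1(X)}\gamma .
\]
Barnes' expansion gives the same expression for $\h^{\mu_X}\pi_*s$ with $A_X(\alpha)$ in place of $\gamma$, up to the choice of a square root. So $\gamma=\pm A_X(\alpha)$, which proves \eqref{orlov}.

\medskip
\noindent{\bf Step 4: conclusion.} Take $\theta$ close to $\pi(k-1)/k$, so that $|\theta-\theta_j|<\pi$ for all $j$. Along this ray $\bigoplus\Psi_j^{\rm an}$ tends to an invertible matrix. Let $F_j$ be the space $F(\theta,a)$ of $X$ at $(Q,\sigma_j)$. By \eqref{orlov}, in terms of $K$-theory,
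\[
F_P(\theta,a)=\bigoplus_j\pi^*F_j\otimes\O(-j).
\]
Since $R\pi_*\O(-l)=0$ for $0<l<k$, the form $\chi$ on this sum is block triangular, and its diagonal blocks are the forms on the $F_j$. So $F_P(\theta,a)$ is unimodular. By the divisor equation, the points considered fill an open set which meets the polydisc $|q|<q_0$. Lemma \ref{prop} completes the proof.
\end{proof}

\section{Dubrovin conjecture for zero loci}\label{s6}

\begin{thm}\label{main}
Let $X$ satisfy $(\Gamma_\Bbbk)$ and let $E$ be globally generated. For $(Q,\tau)$ in a polydisc around $0$, with $\prod Q_i\neq0$, the following hold at the point $(Q,\iota^*\tau)$ of the quantum cohomology of $Y$.
\begin{enumerate}
\item The system \eqref{deh} converges on $\iota^*H(X)$, and its Stokes projectors preserve $\iota^*K(X)\otimes\Bbbk$.
\item If $E$ is visible, the system converges on all of $H(Y)$, and its Stokes projectors preserve $K(Y)\otimes\Q$.
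\item If $E$ is visible and ample, they preserve $K(Y)\otimes\Bbbk$.
\end{enumerate}
If $\ka$ is ample, the same holds at every point of $\iota^*H^2(X,\C)$.
\end{thm}
\begin{proof}
Let $P=\P(V\oplus\O)$, and let $j\colon X\to V\subset P$ be the zero section. Then
\[
H(P)=H(X)[\la]/(\la\e),\qquad\la=p,\qquad j_*a=\e a,\qquad\ker p=j_*H(X).
\]
By Proposition \ref{pb}, $P$ satisfies $(\Gamma_\Bbbk)$. We study it at the points $(Q',q,\pi^*\tau^*)$. A small change of $a$ does not affect a projector, so we may assume that $(\theta,a)$ is admissible for $P$ at $q=0$.

\medskip
\noindent{\bf Step 1: the limit $q\to0$.} For small $q\neq0$, the operator $q^p\Pi_P(q)q^{-p}$ is constant in $\log q$, by Lemma \ref{growth}(2). Since $\Pi_P(q)$ is single-valued, this constant commutes with $e^{2\pi ip}$, hence with $p$. So $\Pi_P(q)$ is constant, and it equals $\Pi_P(0)$ by Lemma \ref{growth}(1). Therefore $\Pi_P:=\Pi_P(0)$ commutes with $p$ and preserves $\Lambda_P=Q'^{-\om}A_P(K(P)\otimes\Bbbk)$.

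\medskip
\noindent{\bf Step 2: the twisted theory.} A trivial summand does not change $M_V^\la$. At $q=0$ the series $\mathbf I1$ of \eqref{mirror} is $e^{tp/\h}M_V^p1$, which has the shape of a $J$-function. So $M_P|_{q=0}$ is the operator induced by $M_V^\la(Q',\tau^*)$ on $H(X)[\la]/(\la\e)$.

Reducing modulo $\la$, we see that $M_V^0$ converges. By \eqref{QS} at $\la=0$, the map $\tau^*\mapsto\tau$ is convergent and locally invertible, and $M_E$ converges. Again by \eqref{QS}, $M_Pj_*=j_*M_E(Q,\tau)$. Hence $Z_Pj_*=j_*Z_E$, and $\Pi_Pj_*=j_*\Pi_E$.

Put $w=[\O(-1)]$. Then $K(P)=K(X)[w]/((1-w)g)$, where $g=\sum(-w)^l\Lambda^lE=j_*1$ has degree $r$ and invertible leading coefficient. So the kernel of $1-w$ is $j_*K(X)$. By Riemann--Roch and the identity $\Gamma(1+y)\Gamma(1-y)=\pi y/\sin\pi y$,
\[
A_P(j_*\alpha)={\rm const}\cdot j_*\big(e^{\pi ic_1(E)}\G(E)^{-1}A_X(\alpha)\big).
\]
The exponential converts $Q'^{-\om}$ into $Q^{-\om}$. So $\Lambda_P\cap\ker p$ is a constant multiple of $j_*\Lambda_E$, where
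\[
\Lambda_E=Q^{-\om}\G(E)^{-1}A_X(K(X)\otimes\Bbbk).
\]
Thus $\Pi_E$ preserves $\Lambda_E$. Since $\G(TY)=\iota^*(\G(TX)\G(E)^{-1})$, assertion (1) follows from \eqref{QL}.

\medskip
\noindent{\bf Step 3: proof of (2).} Convergence follows from Theorem \ref{transfer}. Let $N$ be a finite-dimensional graded $\A_\C$-module, with grading operator $\mu_N$. As $\A_\C$ is graded and contains $M_E$ and $\ka$, the matrix $Z_N=M_E^{-1}\h^{-\mu_N}\h^\ka$ is defined. The operator $\h(\partial_\h Z_N)Z_N^{-1}+\mu_N$ is the action of an element of $\A_\C$ which does not depend on $N$. On the faithful module $H(X)$ this element is $\U_E/\h$. So $Z_N$ solves a system \eqref{deh} whose eigenvalues are among those of $\U_E$.

Homogeneous module maps commute with the Stokes projectors of these systems. On $N=\A_\C$ the projector thus commutes with right multiplications, so it is left multiplication by an element $\Pi\in\A_\C$. Using the maps $x\mapsto xv$ for homogeneous $v\in N$, we see that the projector on every $N$ is the action of $\Pi$. In particular $\Pi=\Pi_E$ and
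\begin{equation}\label{pi}
\Pi_Y=\varrho(\Pi_E).
\end{equation}

Put $\Delta=Q^{-\om}\G(TX)\G(E)^{-1}\in\A_\C$. The element $(2\pi i)^{-\deg}\Delta^{-1}\Pi_E\Delta(2\pi i)^{\deg}$ of $\A_\C$ preserves $H^\bullet(X,\Q)$, by Step 2. So it lies in $\A$. Its image under $\varrho$ is rational, and by \eqref{pi} this is assertion (2).

\medskip
\noindent{\bf Step 4: proof of (3).} Since $E$ is ample, $p$ is ample on the divisor $\P(V)\in|p|$. A curve of $p$-degree $0$ is therefore disjoint from this divisor, and it lies in $V$, where $p=0$. So at $q=0$ the operator $\U_P$ acts on the subsystem $pH(P)$ by a cup product. Let $u_0$ be its only eigenvalue.

Replacing $(\theta,a)$ by $(\theta+\pi,-a)$ if necessary, we may assume that $\Re(e^{-i\theta}u_0)<a$. Then $pF_P=0$, by Lemma \ref{growth}(1) applied to $pH(P)$. Hence $F_P=j_*F_E$, and $j_*$ identifies $F_E\cap\Lambda_E$ with the unimodular module $F_P\cap\Lambda_P$. The Koszul resolutions give
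\[
\chi_P(j_*\alpha,j_*\alpha')=\sum_l(-1)^l\chi_X(\alpha,\alpha'\otimes\Lambda^lE^\vee)=\chi_Y(\iota^*\alpha,\iota^*\alpha').
\]
So $\iota^*$ is injective on $F_E$, and $\iota^*F_E$ is spanned by a submodule of $K(Y)\otimes\Bbbk$ on which $\chi_Y$ is unimodular.

The projector $\Pi_E$ preserves $\ker\iota^*$ and has image $F_E$, so it kills $\ker\iota^*$. By \eqref{pi} and Theorem \ref{transfer}(3), $F_Y\subseteq\iota^*H(X)$. Hence $F_Y=\iota^*F_E$ is unimodular, which proves (3).

Finally, let $\ka$ be ample. A real translation of $\dl$ along $\ka$ only rescales $\h$, and it moves any $\dl\in H^2(X,\C)$ into the polydisc.
\end{proof}

\begin{cor}\label{uncond}
Let $X$ be an iterated projective bundle over a product of Grassmannians, or over a variety without rational curves. Then Theorem \ref{main} holds unconditionally, with $\Bbbk=\Z$. In particular, at the points considered there, the Stokes decomposition of the whole of $H(Y)$ is defined
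\begin{itemize}
\item over $K(Y)$, if $Y$ is a complete intersection of very ample divisors in such an $X$;
\item over $K(Y)\otimes\Q$, if $Y$ is cut out by a globally generated homogeneous bundle on a product of Grassmannians.
\end{itemize}
\end{cor}
\begin{proof}
Without rational curves, $\U$ has one eigenvalue and $(\Gamma_\Z)$ is trivial. A product of Grassmannians has semisimple small quantum cohomology, so its quantum cohomology converges \cite{Co3}. The refined Dubrovin conjecture holds for it \cite{GGI}, \cite[Proposition 5.11]{CDG}, so $(\Gamma_\Z)$ holds by Lemma \ref{prop}. Now apply Propositions \ref{pb} and \ref{vis}.
\end{proof}

At a point where $\U$ has simple spectrum, each $B_u$ is spanned by a Stokes solution $s_u$ with $[s_u,s_u)=1$. The $K$-theoretic form of the refined Dubrovin conjecture \cite[\S2.3]{IrG} says that the $s_u$ lie in the Gamma lattice. They then form an exceptional basis, which determines the Stokes and central connection matrices.

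\begin{cor}\label{dub}
Let $X$ have convergent, generically semisimple quantum cohomology, and satisfy this conjecture. Let $E$ be visible and ample. Then $Y$ satisfies the conjecture at every point of Theorem \ref{main} where $\U$ has simple spectrum.
\end{cor}
\begin{proof}
By Theorem \ref{main}(3), each $B_u$ is generated by a class $\alpha_u$ with $\chi(\alpha_u,\alpha_u)=\pm1$. We must show that all signs are positive. The proofs of Lemma \ref{prop} and Proposition \ref{pb}, and Step 4 above, remain valid with ``$\det\chi=1$'' in place of ``unimodular''. This gives the positive sign for all $u\neq u_0$.

It remains to see that $\det\chi>0$ on $K^0(Y)$. Up to a unipotent factor, $\chi$ is the form $\int_Y(-1)^{\deg a}a\cup b$ on even cohomology. Fix an ample class $L$. An orthogonal basis of real primitive classes splits this form into strings $x,Lx,\dots,L^{m-1}x$. Such a string has determinant $\epsilon^m$, where $\epsilon=(-1)^{\deg x}\int_Yx^2L^{m-1}$. By the Hodge--Riemann relations, $\epsilon>0$ for classes of type $(l,l)$, and the other primitive classes come in pairs with equal signs.
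\end{proof}

\begin{rem}\label{sharp}
Let $Y$ be any smooth projective variety and $N>\dim Y$. Choose a very ample $L$ such that $K_Y+L$ has degree at least $N$ on all curves. Let $X$ be the double cover of $\P(L^{-1}\oplus\O)$ branched along a general member of $|2(N+2)p|$.

Then $K_X$ is the pull-back of $Np+K_Y+L$, so it has degree at least $N$ on all curves. All genus zero invariants of non-zero degree vanish for dimension reasons, and $X$ satisfies $(\Gamma_\Z)$. The zero section lifts to a divisor $Y\subset X$ onto which $X$ retracts, so $\iota^*$ is onto in cohomology and in $K$-theory. Thus Theorem \ref{main}(1) for arbitrary line bundles would imply $(\Gamma_\Z)$ for all smooth projective varieties.
\end{rem}

\end{document}
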